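# Generic identifiability of complex tensors in every subgeneric rank, for all but finitely many formats

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chiantini, Ottaviani, and Vannieuwenhoven verified by computer that, in spaces of dimension at most 15000, a generic complex tensor of subgeneric rank has a unique rank decomposition, apart from two infinite families and four isolated cases. Their list of exceptions is conjectured to be complete in all dimensions. We prove this conjecture up to finitely many formats: there is an absolute constant such that, in every tensor space of larger dimension and of any order, the two known families are the only exceptions. The result includes the largest subgeneric rank, even when the secant variety is a hypersurface. The proof combines collisions of points with vector bundles on elliptic curves. The constant is not made explicit.

## 1. Introduction

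Let $d\ge3$ and $n_1\ge\dots\ge n_d\ge2$. A tensor $\mathfrak A\in\mathbb C^{n_1}\otimes\dots\otimes\mathbb C^{n_d}$ has *rank* $r$ if $r$ is the least number of terms in an expression
$$\mathfrak A=\sum_{i=1}^r \mathbf a_i^1\otimes\dots\otimes\mathbf a_i^d .$$
It is *identifiable* if these terms are unique up to order. In applications such as latent class models [3], the terms are the quantities to be recovered, so identifiability decides whether recovery is possible.

The format $(n_1,\dots,n_d)$ is *generically $r$-identifiable* if a general point of the $r$-secant variety of the Segre variety is a sum of $r$ rank-1 tensors in only one way. Put
$$\Pi=\prod_{k}n_k,\qquad n=1+\sum_k(n_k-1),\qquad \underline r=\lceil \Pi/n\rceil-1 .$$
Counting parameters excludes identifiability for $r>\Pi/n$. The ranks $r\le\underline r$ are called *subgeneric*.

Kruskal's criterion [14] covers only a small part of this range. For three factors of dimension at least four, Strassen [18] and Bocci, Chiantini, and Ottaviani [7] reached $r\le\Pi/n-n_1$. The nondefectivity theorem of Blomenhofer and Casarotti [5], combined with a theorem of Massarenti and Mella [15], gives $r\le \Pi/n-n-1$ for every format. For binary tensors, Casarotti and Mella [8] treated all subgeneric ranks except possibly the last. The passage from nondefectivity to identifiability in [15] requires $(r+1)n\le\Pi$, so it does not reach $\underline r$ unless $n$ divides $\Pi$.

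A complete list of exceptions was conjectured in [7], building on Abo, Ottaviani, and Peterson [1]. Chiantini, Ottaviani, and Vannieuwenhoven [11] confirmed it for $\Pi\le15000$. We prove it for all large $\Pi$.

**Theorem 1.1.** *There is an absolute constant $\Pi_0$ with the following property. If $d\ge3$ and $\Pi\ge\Pi_0$, then the format $(n_1,\dots,n_d)$ is generically $r$-identifiable for every $r\le\underline r$, except in these cases:*

| $(n_1,\dots,n_d)$ | $r$ | type |
|---|---|---|
| $(b,b,2,2)$ | $2b-1$ | defective [1] |
| $n_1>\prod_{k\ge2}n_k-\sum_{k\ge2}(n_k-1)$ | $r\ge\prod_{k\ge2}n_k-\sum_{k\ge2}(n_k-1)$ | unbalanced [7] |

The constant does not depend on $d$, and no bound on the ratios of the $n_k$ is assumed. In particular, no further infinite family of exceptions exists. We do not estimate $\Pi_0$, so the theorem falls short of the full conjecture by the finitely many formats with $15000<\Pi<\Pi_0$.

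**Corollary 1.2.** *For $\Pi\ge\Pi_0$ and $r\le\underline r$, outside the cases in the table, the $r$-secant variety has the expected dimension $rn-1$.*

Section 2 reduces the theorem to a statement about Hessians and proves it when $\Pi\ge n^5$. Section 3 treats formats with two dominant factors, and section 4 treats formats with a long first factor. The remaining formats are handled in section 5, which completes the proof. Section 6 contains conclusions and open questions.

**Notational conventions.** Let $A_k=\mathbb C^{n_k}$. We write $A=A_1$, $B=A_2$, $C=A_3\otimes\dots\otimes A_d$ and $U=B\otimes C$, of dimensions $a,b,c,u$. The Segre varieties in $\mathbb P(A\otimes U)$, $\mathbb PU$ and $\mathbb PC$ are $X$, $Y$ and $Z$. Points are identified with rank-1 tensors, and $T_x$ is the affine tangent space at $x$. Put $m=\dim Y$ and $\ell=\dim Z-1$, so that $m=b+\ell$ and $n=a+m$. For a rank $r$, put
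$$v=u-r,\qquad \rho=v-m,\qquad \sigma=v/m,\qquad \varepsilon=\Pi-rn=av-rm .$$

We argue along an infinite sequence of distinct formats and pass to subsequences freely. The symbols $O$ and $o$ refer to this sequence, and all assertions concern its sufficiently late terms. "By symmetry" means that a general member of an irreducible family, stable under permuting the points, has the same discrete invariants at every point.

## 2. A sufficient condition for generic identifiability

We use three standard facts about general points. In the first two, $G$ is a linear system on an irreducible variety.

* **(G1)** Any $q\le\dim G$ general points impose independent conditions on $G$.
* **(G2)** If the image of the map given by $G$ has dimension greater than $t$, and $q\le\dim G-t$, then the subsystem through $q$ general points contains a general $t$-dimensional subspace of $G$. Indeed, the corresponding linear section of the image is irreducible and nondegenerate.
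* **(G3)** If $r<u-m$, the span of $r$ general points of $Y$ contains no other point of $Y$. This is the trisecant lemma [10].

Suppose that $r\le a$ and $r<u-m$. A general tensor $\sum a_i\otimes y_i$ determines $R=\langle y_1,\dots,y_r\rangle$ as the image of its flattening, so it is identifiable by (G3). This argument, taken from [7], settles the unbalanced formats.

Identifiability for $r$ implies it for smaller ranks. We may therefore assume that $a\le u-m$ and $r=\underline r>a$, except that we take $r=2b-2$ for the format $(b,b,2,2)$. Then
$$m\to\infty,\qquad c\ge3,\qquad \rho\ge1,\qquad 1\le\varepsilon\le2n,\qquad \sigma=\frac un+\frac{\varepsilon}{nm}.$$

Let $H\in(A\otimes U)^*$ annihilate $T_x$, where $x=a_1\otimes y$. Its Hessian at $x$ is a quadratic form on $A/a_1\oplus T_y/y$ of the shape $\left(\begin{smallmatrix}0&J\\ J^T&*\end{smallmatrix}\right)$. It has the maximal rank $\min(n-1,2m)$ exactly when $J$ has maximal rank and the kernel of the Hessian lies in $A/a_1$.

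Call the format *regular* if, for general $x_1,\dots,x_r\in X$, the spaces $T_{x_i}$ are independent and a general $H$ annihilating them has a Hessian of maximal rank at $x_1$. The following is a form of the Hessian criterion of [11].

**Proposition 2.1.** *A regular format is generically $r$-identifiable.*

*Proof.* The addition map is generically finite, so it is étale at every decomposition of a general $p=\sum a_i\otimes y_i$. For each decomposition, the second fundamental form of the secant variety at $p$, evaluated on $H$, is the orthogonal sum of the Hessians at the summands. Its kernel therefore contains the summands of every decomposition. By regularity it lies in $A\otimes R$. Now apply (G3) and the independence of the $y_i$. ∎

Regularity may be checked in a limit. If a limit of the spaces $\sum T_{x_i}$ has dimension $rn$, then general tangent spaces are independent, and every form annihilating the limit is a limit of forms annihilating them.

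As in the differential Horace method [2], our limits contain some conditions that can be moved while the others stay fixed. We use the following consequence of the implicit function theorem.

**Lemma 2.2.** *Let $M_\theta:G\to\mathbb C^k$ be linear maps depending algebraically on a point $\theta$ of a smooth variety. Suppose that $M_\theta$ is onto, $M_\theta H=0$, and $\theta'\mapsto M_{\theta'}H$ is a submersion at $\theta$. Then a general element of $G$ lies in the kernel of some surjective $M_{\theta'}$.*

We also use Rado's theorem [16]: general vectors of subspaces $V_1,\dots,V_q$, one from each, span a space of dimension $\min_S\big(\dim\sum_{i\in S}V_i+q-|S|\big)$. If the dimension of the sum depends only on $|S|$, it is concave in $|S|$.

The next lemma is the stationarity argument of Blomenhofer and Casarotti [5, 6].

**Lemma 2.3.** *Let $V$ be an irreducible representation of a connected group. General translates of subspaces of dimension at most $k$ are independent if their dimensions add up to at most $\dim V-k^2$. General translates of one $k$-dimensional subspace span $V$ if their dimensions add up to at least $\dim V+k^2$.*

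*Proof.* Suppose that $D=V_1\cap\sum_{i>1}V_i\ne0$. If $D$ does not depend on the $V_i$ with $i>1$, then their sum contains all translates of $D$ and equals $V$. Otherwise, adding a further translate of some $V_i$ enlarges $D$. Hence fewer than $k$ additions make the spaces other than $V_1$ span $V$. Both assertions follow. ∎

**Proposition 2.4.** *If $\Pi\ge n^5$, the format is regular.*

*Proof.* Here $d\ge6$. Take three general points in a subspace of format $(2,2,2,2)$ in the first four factors. Their tangent spaces span a space $V^-$ of dimension $3n-1$, because the third secant variety of $(\mathbb P^1)^4$ has defect one [9]. The relation $\xi_1+\xi_2+\xi_3=0$ comes from the rational normal quartic through the points, so $\xi_1$ is not in the span of the points. Moving the first point in the fifth and sixth factors and differentiating the relation, we obtain limits $V^-+\langle w\rangle$. Here $w$ is general in a space $V^+\supset V^-$ of dimension $3n+1$.

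Write $r-1=3q+j$ with $0\le j\le2$, so that $q\ge n^4/3-2$. Take $q$ general translates of this triple, $j$ general points, and a further general point $x_0$. By Lemma 2.3, the spaces $V_i^+$ span $A\otimes U$. By the same lemma, the $V_i^-$, the $j$ tangent spaces and the second osculating space at $x_0$ are independent, since the last has dimension at most $n^2/2$.

Let $G$ be the annihilator of the $V_i^-$ and the $j+1$ tangent spaces. It has dimension $q+\varepsilon$ and realizes every Hessian at $x_0$. A general Hessian has maximal rank [12, Chapter 1].

By concavity, any $k\ge1$ of the $V_i^+$ span more than $k$ dimensions in $G^*$. By Rado's theorem, general $w_i\in V_i^+$ are independent in $G^*$, and remain so when a second vector of any one $V_i^+$ is added. Thus a general $H\in G$ killing the $w_i$ is nonzero on every $V_i^+$, and Lemma 2.2 applies. ∎

## 3. Formats with two dominant factors

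Let $E$ be an elliptic curve. We use the following facts [4, 19].

* Every vector bundle on $E$ is a direct sum of semistable bundles, and tensor products of semistable bundles are semistable.
* A semistable bundle of positive degree has $h^0=\deg$ and $h^1=0$.
* A general bundle of given rank and determinant is a direct sum of pairwise nonisomorphic stable bundles of the same slope.

A general bundle $\mathcal A$ therefore has no nonzero nilpotent endomorphism. For a subbundle $\mathcal K$ this gives $\mathrm{Ext}^1(\mathcal K,\mathcal A/\mathcal K)=\mathrm{Hom}(\mathcal A/\mathcal K,\mathcal K)^*=0$. Hence the subbundles with the rank and degree of $\mathcal K$ form a family of dimension at most
$$\chi(\mathcal K,\mathcal A/\mathcal K)=\operatorname{rk}\mathcal K\,\deg\mathcal A-\operatorname{rk}\mathcal A\,\deg\mathcal K. \tag{3.1}$$

**Lemma 3.1.** *There is an embedding $z:E\to Z$ with $C^*=H^0(L)$, where $L$ is a line bundle of degree $c$.*

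*Proof.* Start with a complete series of degree $n_3$ and add one factor at a time. Given $L$, choose $n_k-1$ line bundles $L_i\not\cong L$ of the same degree, and let $\phi_i$ be a ratio of two general sections of $L_i$. Map $E$ to $\mathbb P^{n_k-1}$ by $(1:\phi_1:\phi_2:\cdots)$. A relation $g_0+\sum\phi_ig_i=0$ with $g_i\in H^0(L)$ forces $g_i\in H^0(L\otimes L_i^{-1})=0$ for $i\ge1$. So the product series is again complete. ∎

Given distinct points $t_j\in E$ and subspaces $A^j\subset A$, let $\mathcal A$ be the bundle of $A$-valued functions with at most simple poles at the $t_j$ and residues in $A^j$. It has degree $\sum\dim A^j$, and $A^j\subset H^0(\mathcal A(-t_j))$.

**Lemma 3.2.** *Let the $A^j$ be general, of positive dimensions $k$ or $k-1$ adding up to $r$, with $20k\le\min(a,r-a)$. Then:*

1. *$\mathcal A$ is a general bundle of its rank and determinant;*
2. *given $\mathcal A$, the subspace $A^1\subset H^0(\mathcal A(-t_1))$ is general;*
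3. *given $\mathcal A$, the residue map $\mathcal A_{t_1}\to A^1$ is a general quotient of the fiber.*

*Proof.* We first show that only scalars preserve all the $A^j$, assuming just $r>a+4k$ and $a\ge4k$. By Kac's theorem [13], it suffices to show that the general configuration is indecomposable. Suppose that it splits, with dimensions $a=a'+a''$, $0<a'\le a''$, and $\dim A^j=k_j'+k_j''$. Counting Schubert conditions gives
$$\sum k_j'(a''-k_j'')\le a'a'',\qquad \sum k_j''(a'-k_j')\le a'a''.$$
The first inequality gives $\sum k_j'\le\min(a'+2k,2a')$. The second then gives $\sum k_j''\le a''+2k$. So $r\le a+4k$, a contradiction.

An endomorphism of $\mathcal A$ is a matrix with simple poles and residues in $\mathrm{Hom}(A/A^j,A^j)$. Serre duality pairs these residues perfectly with the variations of the $A^j$. An endomorphism orthogonal to all variations is thus constant and preserves the $A^j$, so it is scalar. Hence the Kodaira–Spencer map is onto $H^1(\mathrm{End}_0\mathcal A)$, which proves (1). Applying (1) without $A^1$ gives (3), because the elementary modification at $t_1$ exchanges subspaces of one fiber with quotients of the other.

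For (2), fix $\mathcal A$. The deformations of $A\subset H^0(\mathcal A)$ that keep the coranks at the $t_j$ are the tuples $\phi_j\in\mathrm{Hom}(A/A^j,A^j)$ with $\sum\phi_j=0$. We must prescribe their restrictions to $A^1$ arbitrarily, subject to having sum zero. By duality, this is possible if every map $\pi:A\to A/A^1$ sending each $A^j$ into its projection is a multiple of the projection.

To check this, specialize all but $A^1,\dots,A^5$ into a complement of $A^1$. After subtracting a multiple of the projection, $\pi$ vanishes on this complement. Its image then lies in the projections of both $A^2+A^3$ and $A^4+A^5$, so it is zero. ∎

**Proposition 3.3.** *If $c\le b^{1/20}$ and $\rho/m$ is bounded away from zero, the format is regular.*

*Proof.* Fix $\delta\in(0,\frac12]$ with $r/a\ge1+\delta$.

*Step 1: the limit.* Divide the $r$ points into blocks of size $k$ or $k-1$, with $k\sim b^{2/3}$. Choose general $t_j\in E$ and general subspaces $A^j$, $B^j$ of these dimensions. Let $\mathcal A$, $\mathcal B$ be the resulting bundles. In block $j$, take bases $a_i$ of $A^j$ and $b_i$ of $B^j$, and the points $a_i\otimes b_i\otimes z(t_j+\tau\lambda_i)$ with distinct $\lambda_i$. As $\tau\to0$, the limit of the span of their tangent spaces contains
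$$(A^j\otimes B+A\otimes B^j)\otimes z(t_j),\qquad A^j\otimes B^j\otimes z'(t_j),\qquad a_i\otimes b_i\otimes T_{z(t_j)} .$$

The annihilator of the first two kinds of spaces is $G=\mathrm{Hom}(\mathcal A,\mathcal V)$, where $\mathcal V=\mathcal B^*\otimes L$. By semistability,
$$\dim G=abc-r(a+b)=r\ell+\varepsilon\le bc^2 .$$
Let $N_j=T_{z(t_j)}/\langle z(t_j),z'(t_j)\rangle$, of dimension $\ell$. For $H\in G$ and $\nu\in N_j$, contraction with $\nu$ gives a bilinear form $H_\nu$ on $H^0(\mathcal A(-t_j))\times H^0(\mathcal B(-t_j))$. The remaining $r\ell$ conditions are
$$H_\nu(a_i,b_i)=0\qquad(\nu\in N_j). \tag{3.2}$$
They depend on the bases, whereas $G$ does not.

*Step 2: morphisms of given rank.* We count these in the manner of Schofield [17]. The slopes of $\mathcal A$ and $\mathcal V$ differ by $\Delta=\dim G/ab$, and $a\Delta\le c^2$. Let $H$ have image $\mathcal I$ of rank $g$. By (3.1), such morphisms form a family of dimension at most
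$$\chi(\mathcal A,\mathcal I)+\chi(\mathcal I,\mathcal V)+\hom(\mathcal V,\mathcal I)\le ag\Delta+\hom(\mathcal V,\mathcal I)\le 2gc^2. \tag{3.3}$$
Here $\hom(\mathcal V,\mathcal I)$ counts the stable summands of $\mathcal V$ contained in $\mathcal I$. Applying the first bound to the quotient of $\mathcal V$ by those summands shows that a general $H$ has rank $b$. It has rank $b$ at $t_1$, because $t_1$ is general relative to $\mathcal A$ and $\mathcal B$.

*Step 3: the rank of $H_\nu$.* Fix $t=t_j$ and $\nu\neq0$. Put $L'=L(-2t)$ and $\mathcal I'=\mathcal I(-t)$. All slopes of $\mathcal I'$ lie between $r/a-1$ and $c-1-r/b$, hence in $[\delta,c-2-\delta]$. The form $H_\nu$ is pulled back from the pairing given by $\nu$ on $H^0(\mathcal I')\times H^0(\mathcal I'^*\otimes L')$.

The kernel of $\mathcal A(-t)\to\mathcal I'$ has all slopes at most $r/a-1$, and its degree falls short of this bound by at most $g\Delta$ in total. So its $h^1$ is at most $g\Delta/\delta$. The same holds for $\mathcal B(-t)\to\mathcal I'^*\otimes L'$, whose cokernel has length at most $g\Delta$. Pulling back therefore lowers the rank of the pairing by at most $3g\Delta/\delta$.

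View $\nu$ as a nonsplit extension $0\to\mathcal O\to\mathcal E\to L'\to0$. The pairing has rank $\deg\mathcal I'-\hom(\mathcal E,\mathcal I')$. The two slopes $d_1,d_2$ of $\mathcal E$ are at least $\frac12$ and add up to $c-2$. A semistable summand of $\mathcal I'$ of slope $x$ contributes
$$x-(x-d_1)_+-(x-d_2)_+\ge\delta$$
per unit of rank. The only correction comes from maps from a stable factor of $\mathcal E$ to a summand of the same slope. These are maps to $\mathcal V(-t)$, so the correction is at most $2(2b\Delta+1)$. Consequently
$$\operatorname{rk}H_\nu\ge\delta g/2\qquad\text{if } g\ge b^{1/5}. \tag{3.4}$$

Suppose instead that $0<g<b^{1/5}$ and $H_\nu=0$ for all $\nu\in N_j$. We claim that $\varepsilon\ge b/2$. Since $3g\Delta/\delta<1$, each stable factor $\mathcal S$ of $\mathcal I'$ has $\hom(\mathcal E,\mathcal S)=\deg\mathcal S$. It must then be a stable factor of $\mathcal E$.

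If $\mathcal S=\mathcal E$, then $c-2=1$. If $\mathcal S$ is a line bundle, then $N_j$ annihilates $H^0(\mathcal S)\cdot H^0(\mathcal S^*\otimes L')$, which has codimension at most one in $H^0(L')$. This gives $\ell=1$, $c=4$ and $\deg\mathcal S=1$. In both cases $\ell=1$ and $\mathcal S$ has slope $c/2-1$, so $r\le cb/2$. Now
$$\varepsilon=\tfrac{cb}2(a-b-1)+\big(\tfrac{cb}2-r\big)(a+b+1).$$
When positive, this is at least $b/2$, unless $a=b$, $c=4$ and $r=2b-1$. That is the excluded case $(b,b,2,2)$, so the claim holds.

*Step 4: the conditions (3.2).* Let a bilinear form have rank at least $g'$, where $100\ell\le g'\le k-1$. The pairs of subspaces of dimension $k$ or $k-1$ on which its rank drops below $10\ell$ have codimension at least $kg'/5$. To see this, distinguish whether or not the first subspace already lowers the rank to $g'/2$.

We have $k^2/\dim G\to\infty$ and $k/c^2\to\infty$. So Lemma 3.2(2), (3.3) and (3.4) give the following for every block and every $H\in G$ of rank $g$:

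* if $g\ge b^{1/5}$, then $H_\nu$ has rank at least $10\ell$ on $A^j\times B^j$ for all $\nu\ne0$;
* if $g<b^{1/5}$ and all $H_\nu$ vanish on $A^j\times B^j$, then all $H_\nu$ are zero.

Consider the incidence variety of bases and solutions of (3.2), and its component that dominates the space of bases. The morphisms with $g<b^{1/5}$ form a family of dimension $o(k)$. If such an $H$ has a nonzero $H_\nu$ on some block, it imposes at least $k-1$ conditions on the bases. If it has none, then $\varepsilon\ge b/2$, and every solution space has larger dimension than this family. So the general $H$ on our component has $g\ge b^{1/5}$.

For such an $H$, the common zeros of the $H_\nu$ in $A^j\times B^j$ form a cone that is a complete intersection and is smooth in codimension one. It is therefore irreducible. So the incidence variety over these $H$ is irreducible, of codimension $r\ell$, and dominates $G$. Thus the limit has dimension $rn$, and we may choose $H$ general in $G$ before choosing the bases.

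*Step 5: the Hessian.* Work in block 1, with $t_1=0$ and $\lambda_1=0$. Let $H_\tau\to H$ annihilate the tangent spaces for $\tau\neq0$. Along $E$ it factors as $H_\tau(t)(\alpha,\beta)=h_{\tau,t}(\iota\alpha,\iota\beta)$, where $\iota$ multiplies the coordinates of $a_i$ and $b_i$ by $t-\tau\lambda_i$. The limit $h=h_{0,0}$ is the form of rank $b$ induced by $H$ on $\mathcal A_0\times\mathcal B_0$.

Use $(\iota\alpha,\iota\beta)$ as coordinates at the first point of the block, and scale the directions $\nu$ normal to $E$ by $\tau$. The Hessian then converges to
$$h(\alpha,\beta)-\sum_{i\ge2}\mu_i\big(\alpha_iH_\nu(a_i,b_1)+\beta_iH_\nu(a_1,b_i)\big),\qquad \mu_i=1/\lambda_i, \tag{3.5}$$
on the hyperplane $\alpha_1=\beta_1$ of $\mathcal A_0\oplus\mathcal B_0\oplus N_1$. Here $\alpha_i$ and $\beta_i$ are the coordinates of the residues. It suffices to find one choice of bases and of the $\mu_i$ for which (3.5) has maximal rank.

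Prescribe general linear forms $\alpha_1,\dots,\alpha_{\ell+1}$ on $A^1$ and $\beta_1,\dots,\beta_{\ell+1}$ on $B^1$, and a basis $\nu_2,\dots,\nu_{\ell+1}$ of $N_1$. Since the $H_\nu$ have rank at least $10\ell$, we can solve linear equations successively for bases that satisfy (3.2), have these first coordinates, and satisfy
$$H_{\nu_j}(a_i,b_1)=H_{\nu_j}(a_1,b_i)=\delta_{ij}\qquad(2\le i,j\le\ell+1).$$
Take $\mu_i=1$ for $i\le \ell+1$ and $\mu_i=0$ otherwise. The corank of (3.5) is then the corank of $h$ on the subspace given by $\alpha_1=\beta_1$ and $\alpha_i=-\beta_i$ for $2\le i\le\ell+1$. By Lemma 3.2(3), this is a general subspace of codimension $\ell+1$. So the corank is $\max(0,a-b-\ell-1)=\max(0,a-1-m)$, as required. ∎

## 4. Formats with a long first factor

Let $y_1,\dots,y_r\in Y$ be independent, with span $R$. Let $\bar T_i$ be the image of $T_{y_i}$ in $\bar U=U/R$, and let $F_i=\bar T_i^\perp\subset\bar U^*$. We consider configurations with $\dim\bar T_i=m$, so that $\dim F_i=\rho$. General points have this property.

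We keep $v=\dim\bar U$ fixed, but allow other values of $a$ and use only $s$ of the subspaces, where $a\le s\le r$ and $sm\le av$. Call the configuration *good for $(a,s)$* if, for general $a_i\in A$:

* the spaces $a_i\otimes\bar T_i$, $i\le s$, are independent;
* when $sm<av$, a general $H$ annihilating them gives injective maps $\bar T_i\to A^*$.

Goodness is an open condition, and goodness for the original $(a,r)$ implies regularity. Put $\lambda=a/m$.

Take a general member of an irreducible symmetric family of configurations, and suppose that it is not good. Then a general $H$ is nonzero, and it has the same rank $m'=m-e$ on all $\bar T_i$. We attach to it a subspace $F\subset\bar U^*$ in one of two ways:

* **(i)** $F$ is the span of the forms $H(\alpha,\cdot)$, $\alpha\in A$;
* **(ii)** $F$ is the annihilator of the sum of the kernels of the maps $\bar T_i\to A^*$.

Put $f=\dim F$ and $\bar f=v-f$. Let $h$ be the dimension of the family of these $F$, with the configuration fixed.

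**Lemma 4.1.** *We have $e\ge1$ and $h>\lambda\theta$, where $\theta=m'v-mf$.*

*In case (ii), $h\le\bar fm'$. In case (i), $F$ is spanned by the spaces $F\cap F_i$, which have dimension $p=f-m'\ge1$, and $h\le f(\rho-p)$. If moreover $\rho=2$, $p=1$ and the $F_i$ span $\bar U^*$, then*
$$h\le f+1-\min(f,\bar f). \tag{4.1}$$

*Proof.* Let $\varepsilon'\ge\max(1,av-sm)$ be the dimension of the annihilator. Each $H$ imposes $m'$ conditions on each $a_i$, so the forms $H$ sweep out a variety of dimension at least $sm'+\varepsilon'$. If $m'=m$, this forces $\varepsilon'=av-sm$, and the configuration is good. So $e\ge1$. Since $H\in A^*\otimes F$, we get $h\ge sm'+\varepsilon'-af>\lambda\theta$.

In case (i), the forms $H(a_i,\cdot)\in F_i$ span $F$. A tangent vector $\phi:F\to\bar U^*/F$ to the family sends $F\cap F_i$ into $(F_i+F)/F$. Evaluating $\phi$ on a basis taken from the $F\cap F_i$ gives the bound. Case (ii) is the same argument applied to $F^\perp$ and the $\bar T_i$.

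For (4.1), write $F\cap F_i=\langle g_i\rangle$. By symmetry, $g_1,\dots,g_f$ is a basis and $g_{f+1}$ involves all of its elements. The lines $(F_i+F)/F$ with $i\le f$ span $\min(f,\bar f)$ dimensions. So the condition at $g_{f+1}$ imposes at least $\min(f,\bar f)-1$ equations on the $f$ parameters of $\phi$. ∎

The proof of (4.1) applies to any symmetric family of spaces $F$ spanned by lines $F\cap F_i$.

We can reduce to the case where $Y$ has two factors. A *cell* is a coordinate point of $Y$, and the *distance* between two cells is the number of factors in which they differ. Divide the factors of $Y$ into two sets, whose Segre varieties have dimensions $b'-1$ and $c'-1$, and put $Y'=\mathbb P^{b'-1}\times\mathbb P^{c'-1}$.

**Lemma 4.2.** *Every configuration coming from $Y'$ also comes from $Y$. If $Y$ has $q$ cells at mutual distance at least 5, then every direct sum of $q$ configurations from $Y'$ is a limit of configurations from $Y$.*

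*Proof.* For a given cell, let $S$ consist of the cells that differ from it in at most one factor of each set. Projection from the other cells maps $Y$ birationally onto $Y'$. Using those other cells as some of the points $y_i$ proves the first assertion.

For the second, project from the cells outside $S_1\cup\dots\cup S_q$. Place the points of the $i$th configuration near the $i$th center, with their noncentral coordinates multiplied by $\tau$. Rescale each cell of $S_i$ by $\tau^{-j}$, where $j\le2$ is its distance from the center. The coordinates of these points in the other $S_{i'}$ are then $O(\tau)$. ∎

### 4.1. Nearly unbalanced formats

Assume $\rho=o(m)$. We reduce to one of two cases:

* **(I)** $v\le9b/8$ and $\lambda\ge3/2$;
* **(II)** $Y$ has two factors, $b\ge c\ge m/10$, and $20\le\lambda<40$.

If $\dim Z\le m/10$, the original format is in case (I), because $\lambda\ge r/v\ge2-o(1)$. Otherwise, divide the factors into two sets of dimension at least $m/10$. Then $\lambda\to\infty$. Write $A$ as a sum of spaces of dimension $20m$, each taking $20v$ points, and one space of dimension $a'\in[20m,40m)$, taking $\lceil a'v/m\rceil-1$ points. This accounts for at least $r$ points. It suffices to prove goodness for each summand, and Lemma 4.2 puts each of them in case (II). In both cases $s>v$.

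Take $y_i=b_i\otimes z(t_i)$ with general $b_i\in B$ and $t_i\in E$, and form $\mathcal B$ from the lines $\langle b_i\rangle$. Then $\bar U^*=H^0(\mathcal V)$, where $\mathcal V=\mathcal B^*\otimes L$ is a general bundle of rank $b$ and degree $v$. The space $F_i$ lies in $F_i^+=H^0(\mathcal V(-t_i))$, which has dimension $\rho+\ell$.

**Lemma 4.3.** *Given $\mathcal V$ and $t_1,\dots,t_b$, the spaces $F_1,\dots,F_b$ are jointly general $\rho$-dimensional subspaces of $F_1^+,\dots,F_b^+$. If $\rho\ge2$, they span $\bar U^*$.*

*Proof.* The configurations form an open subset of the irreducible family of bundles $\mathcal B$ with sections $b_i\in H^0(\mathcal B(-t_i))$, $i\le b$. So these sections are jointly general. Put $\mathcal V'=\mathcal V(-t_i)$ and $L'=L(-2t_i)$. Then $b_i\in\mathrm{Hom}(\mathcal V',L')$, and $F_i$ is the kernel of $F_i^+\to H^0(L')\to N_i^*$.

Take $P=F_i^+$ in case (I) and $P=F_i$ in case (II). It suffices to show that $\mathrm{Hom}(\mathcal V',L')\to\mathrm{Hom}(P,H^0(L'))$ is onto. In case (II), $P=H^0(\ker b_i)$, and $\ker b_i$ is semistable of degree $\rho$ by Lemma 3.2 applied to $B/b_i$. So in both cases $P$ consists of sections of a semistable bundle of slope less than one, and $P\otimes\mathcal O$ is a subbundle of $\mathcal V'$.

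If the map were not onto, Serre duality would give a nonsplit extension of $L'$ by $P'\otimes\mathcal O$ inside $\mathcal V'$, with $P'\subset P$ and $\dim P'\le c-2$. Its slope is at least $\frac12$ in case (I), and at least $(c-2)/(\rho+1)$ in case (II). Both contradict the semistability of $\mathcal V'$.

The spaces $H^0(\mathcal V(-t))$, $t\in E$, span $H^0(\mathcal V)$, because $\mathcal V$ is globally generated and has no nonzero map to $\mathcal O$. Now $F_1^+$ has dimension $v-b$, the space $F_2^+$ adds at least two, and each further one adds at least one until $\bar U^*$ is filled. So $F_1^+,\dots,F_b^+$ span. Since $\rho b\ge v$, Rado's theorem gives the last assertion. ∎

**Proposition 4.4.** *If $\rho=o(m)$, the format is regular.*

*Proof.* First let $\rho\ge2$, and suppose that the configuration above is not good. Take $F$ as in (i). Since the $F_i$ span and $F\neq\bar U^*$, we have $p<\rho$.

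Let $\mathcal K\subset\mathcal V$ be the subbundle generically generated by $F$, of rank $j$ and degree $k$. The space $F$ is spanned by sections with zeros, so $\mathcal K$ has no nonzero map to $\mathcal O$. Hence $f\le h^0(\mathcal K)=k\le jv/b$. Put $f_0=\max(f,b)$. By (3.1), such $F$ form a family of dimension at most
$$jv-bk+f(k-f)\le \frac{f_0}b(jv-bf).$$

Since $s>v$, symmetry shows that $F$ has rank $j$ at each $t_i$, $i\le s$. So $\dim F\cap F_i^+=f-j$, and the condition $\dim F\cap F_i=p$ has codimension $px$, where $x=\ell+j-m'\in[0,\ell]$. Also $jv-bf=\theta+xv-\ell\bar f$. Lemma 4.3 now gives
$$0\le h\le\frac{f_0}b(\theta+\theta'),\qquad \theta'=x\Big(v-\frac{b^2p}{f_0}\Big)-\ell\bar f .$$
As $h>\lambda\theta$ and $\lambda\ge f_0/b$, we must have $\theta'>0$. This implies $b^2p<ff_0$, so $f>b$ and $p<f^2/b^2$.

Next, $\theta=f(\rho-p)-p\bar f$, so Lemma 4.1 gives
$$1\le\rho-p<\frac{\lambda}{\lambda-1}\cdot\frac{p\bar f}{f}<\frac\lambda{\lambda-1}\cdot\frac{f\bar f}{b^2}.$$
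In case (I), the right side is less than $1$. In case (II), $f+\bar f\le(2+o(1))b$. The inequality then forces $\rho-p=1$ and $f<1.3\,b$, hence $p=1$ and $\rho=2$. Thus $v\le2b$ and $\theta=f-\bar f\ge2$. But (4.1) gives $\lambda\theta<h\le\theta+1$, a contradiction.

Now let $\rho=1$ and write $F_i=\langle g_i\rangle$. A space $F$ as in (i) contains every $g_i$, so it suffices to prove that the $g_i$ span $\bar U^*$ for general points. By Lemma 4.2 we may take $Y=\mathbb P^{b-1}\times\mathbb P^{c-1}$ with $b\ge c\ge3$, so that $r\ge2m-4$.

Suppose that $F=\sum F_i$ has dimension $f\le m$. Lemma 4.3 gives $f\ge3$. Forgetting $y_r$ gives a configuration with $\rho=2$. In it, $F$ moves with $y_r$ in a family of dimension at least $f-1$, which is the rank of its differentials at $y_r$. By (4.1), $f=m$. So $F^\perp=R\oplus\langle w\rangle\subset U$, and this space meets $T_{y_i}$ in $\langle y_i,w_i\rangle$, where
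$$w_i=w+\sum_{j\ne i}\lambda_{ij}y_j .$$

Let all the points move. A tangent vector to the family of the $F$ is a linear form on $F\otimes F^\perp$ that kills each $g_i\otimes y_i$. So the family has dimension at most $m(r+1)-r<rm$. Hence the base locus of $F$ is a curve at each $y_i$, smooth with tangent $w_i$, and the family has dimension $r(m-1)$.

The tangent vectors therefore also kill the derivatives $g_i\otimes w_i+\dot g_i\otimes y_i$ along these curves. Modulo the $g_j\otimes y_j$, these derivatives span at most $m$ dimensions, while their $w$-components span $F$. Taking $y_j$-components, we obtain linear maps $\psi_j:F\to F/g_j$ with $\psi_j(g_i)=\lambda_{ij}g_i$ for $i\ne j$.

If $\lambda_{ij}$ did not depend on $i$, the $T_{y_i}$ would have a common nonzero vector. So by symmetry the $\lambda_{ij}$, $i\ne j$, are distinct. The kernels of the pencil $\psi_j-\lambda$ trace a rational normal curve through $g_j$. It contains all $g_i$, by symmetry, since the pencil drops rank at most $m-1$ times. This curve does not depend on $j$.

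Let $t_i$ be the parameter of $g_i$ on this curve. Then $\lambda_{ij}$ is a Möbius function of $t_i$ with pole $t_j$. After changing $w$, we have $\lambda_{ij}=\beta_j/(t_i-t_j)$ with $\beta_j\ne0$. So $t\mapsto w+\sum_j\beta_jy_j/(t-t_j)$ is a rational normal curve of degree $r$, tangent to $w_i$ at each $y_i$. It is determined by $r-1$ of these tangent vectors, so it stays fixed when $y_1$ moves in the base locus. Hence it lies in $Y$.

If this curve has bidegree $(r-k,k)$, the count of parameters for rational curves through $r$ general points gives
$$b(r-k)+ck+m-3\ge r(m-1),\quad\text{that is,}\quad (b-c)k+(c-3)r\le m-3 .$$
This forces $c=3$ and $k\le1$. But $r$ general points of $\mathbb P^2$ are not collinear. ∎

### 4.2. Other long formats

**Proposition 4.5.** *Suppose that $\rho\ge\delta m$ for a fixed $\delta\in(0,1]$, and that $\lambda\to\infty$. Suppose also that the factors of $Y$ can be divided into two sets of dimension at least $m_0$, where $m_0\to\infty$, and that $Y$ has $\lceil\sigma/m_0^{1/3}\rceil$ cells at mutual distance at least 5. Then the format is regular.*

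*Proof.* Otherwise, case (ii) of Lemma 4.1 gives a subspace $D\subset\bar U$ that meets each $\bar T_i$ in dimension at least $e\ge1$ and satisfies $(a-m')\dim D<a\sigma e$. Such a subspace exists in every limit configuration too. Since $\lambda\to\infty$, it suffices to find a limit in which every subspace meeting the $\bar T_i$ in this way satisfies
$$\dim D\ge\sigma e\Big(1+\frac{\delta m'}{4m}\Big). \tag{4.2}$$
This property passes to direct sums, because $D$ can be degenerated to a direct sum. By Lemma 4.2, we may assume that $Y=\mathbb P^{b-1}\times\mathbb P^{c-1}$ with $b\ge c>m_0$, and that $1+\delta\le\sigma\le2m_0^{1/3}$.

Take $q=\lceil13\sigma/\delta\rceil$ general points. Their tangent spaces span $M=B'\otimes C+B\otimes C'$, where $\dim B'=\dim C'=q$. We claim that the other points can be chosen so that $M/\langle y_1,\dots,y_q\rangle\to\bar U$ is a general surjection.

Choose $2q$ points on a rational normal curve of bidegree $(q-1,q-1)$ in $(B/B')\otimes(C/C')$, scaled to have sum zero. This is their only relation. General rank-1 lifts of these points add up to a matrix of rank $2q$ in $M$. Such matrices form a dense orbit of the stabilizer of $B'$ and $C'$.

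Decompose $\dim M-q-v$ general elements of $M$ in this way. Their images span general translates of a space of dimension $2q-1$, and these are independent by Lemma 2.3, because $q^2m=o(bc)$. So the span of the $q$ points and all the summands meets $M$ exactly in the prescribed kernel. Adding general points proves the claim.

Suppose that $D$ violates (4.2), and let $f$ be its codimension. Then $f>(1+\delta/2)m'$. Choose $e$-dimensional subspaces of the $T_{y_i}/y_i$, $i\le q$, that map into $D$, and let $k$ be the dimension of their sum. In a suitable basis the $T_{y_i}/y_i$ are coordinate subspaces, and each basis vector lies in at most two of them. Degenerating the sum to a coordinate subspace gives $k\ge qe/2$.

As in Lemma 4.1, such sums form a family of dimension at most $km'$. Since a general map sends one of them into some $D$, we have $kf\le f\dim D+km'$. Hence $\dim D\ge k\delta/3>2\sigma e$, a contradiction. ∎

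**Corollary 4.6.** *The format is regular if $u\ge m^{21}$, or $c\le b^{1/20}$, or $\sigma\le\log^2m$.*

*Proof.* By Propositions 4.4 and 3.3, we may assume $\rho\ge\delta m$ and $c>b^{1/20}$. A greedy choice gives $u/(m+1)^4$ cells at mutual distance at least 5. Using only the factors of $Z$, it gives $c/(\dim Z+1)^4$ such cells.

Let $u\ge m^{21}$. The factors can be divided into two sets of dimension at least $\log m$. If $a\ge2(m+1)^4$, then $\sigma\le u/(m+1)^4$ and Proposition 4.5 applies. Otherwise $\Pi\ge n^5$ and Proposition 2.4 applies.

Let $u<m^{21}$. Then $b\ge m/25$, since otherwise the factors would form 24 sets of dimension at least $m/1000$. If $\sigma\le\log^2m$, then $n\ge u/\sigma$ gives $\lambda\to\infty$. Apply Proposition 4.5 with the two sets given by $B$ and $C$. One cell suffices if $\dim Z\ge\log^6m$, and otherwise $c/(\dim Z+1)^4\ge\sigma$. ∎

## 5. The remaining formats

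Throughout this section $u<m^{21}$, $c>b^{1/20}$ and $\sigma>\log^2m$. Hence $b\ge m/25$, $\sigma\le c/2+1$ and $v\le\frac{25}{26}u+1$.

We distribute the points among the slices $e_j\otimes U$, where $e_j$, $j\in\mathbb Z/a$, is a basis of $A$. This kind of specialization goes back to [18, 1, 7]. By itself it loses up to $m$ conditions per slice through rounding. We avoid the loss by creating conditions that can be moved from slice to slice.

### 5.1. The configuration

Call a factor $A_k$, $k\ge2$, *big* if $n_k\ge b/100$. At most 21 factors are big, and the dimensions of the others add up to less than $0.22\,b$. Put $\eta=10^{-5}$. In each big factor fix a subspace $A_k^0$ of dimension $\lceil\eta n_k\rceil$, and put $A_k^0=A_k$ otherwise. Write $\bigotimes_{k\ge2} A_k^0=B^0\otimes C^0$.

Fix constants $t\ll\Lambda\ll\kappa$, with $t$ large in terms of $\eta$ and $3\mid\kappa$. Cut $\mathbb Z/a$ into $\Lambda$ *arcs* of nearly equal length.

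A *group of size $w$* is a set of $w$ general points of $\mathbb PB^0\times l$, where $l$ is a general line in $Z\cap\mathbb PC^0$ in the direction of $A_3$. Its *block* is $P=B'\otimes\langle l\rangle$, where $B'$ is spanned by the $B$-components of its points. Modulo these points, $P$ has dimension $w$. We use the sizes $2,3,4,8,16,\dots$, up to the largest power of two below $\eta b/\Lambda$.

Keep one general point $y_0$ aside. Assign $s_j\le\lceil r/a\rceil$ of the other points to slice $j$, with $s_1+\dots+s_j=jr/a+O(1)$. Some of them belong to groups, subject to the following rules.

* Each group lies in one arc. It has one or two points in each slice it uses, and these slices are more than 10 apart. Two points of a group in the same slice form a *pair*.
* Each slice has exactly $\kappa$ pairs and $O(1)$ single points from groups of each size.

To arrange this for size $w$, partition each arc $\kappa$ times into $O(a/w)$ sets of at most $w/2$ well-separated slices. Put a pair in each slice of a set, and place the remaining points of its group greedily. Each slice then has $O(\log m)=o(\sigma)$ group points. All other points are general in $Y$, and we call them *free*. Let $\Omega$ be the sum of the sizes belonging to the pairs of one slice.

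If $d=3$, also divide each slice into two nearly equal halves without separating any pair. For a point $y_i=b_i\otimes z_i$ of slice $j$, take
$$a_i=e_j+\tau\mu_ie_{j+1}+\tau^2\lambda_ie_{j+2}+\tau^3\alpha_i .$$
Here $\mu_i\in\{0,1\}$ records the half, and the $\lambda_i$ are distinct except that they agree on each pair. For $d\ge4$ take $\mu_i=\lambda_i=0$. The vector $\alpha_i\in A$ is arbitrary for the second point of each pair, and zero otherwise. For $y_0$ take $a_0=\sum e_j$.

As $\tau\to0$, the limit of the span of the tangent spaces contains $A\otimes R$, $a_0\otimes T_{y_0}$ and all $e_j\otimes T_{y_i}$. It contains two further kinds of vectors.

* For each pair it contains $\alpha_i\otimes P$. Indeed, each point of the group is $b\otimes z+b\otimes z'$, where $z$ and $z'$ are multiples of the $Z$-components of the pair. So the span contains the difference of the two vectors $a_i$ tensored with $b\otimes z'$.
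* If $d=3$, then $b_i\otimes z_k\in T_{y_i}\cap T_{y_k}$. For distinct $i,k$ in slice $j$ that do not form a pair, the limit contains $e_{j+1}\otimes b_i\otimes z_k$ if they lie in different halves, and $e_{j+2}\otimes b_i\otimes z_k$ otherwise. We say that these $\pi_j$ tensors are *sent* to slices $j+1$ and $j+2$.

Let $\pi_j'$ be the number of tensors sent to slice $j$. For $d\ge4$, put $\pi_j=\pi_j'=0$.

Let $W_j\subset U$ be spanned by $y_0$, all group points, the tangent spaces at the points of slice $j$, and, for $d=3$, the tensors sent to slice $j$ together with the points of slices $j-1$ and $j-2$. Put $\Phi_j=(R+W_j)^\perp$. Every form $H=(f_j)$ annihilating the limit lies in
$$G=\Big\{(f_j)\in\prod\Phi_j:\ \sum df_j(y_0)=0\Big\}$$
and satisfies
$$H(\alpha_i\otimes P)=0\quad\text{for every pair.} \tag{5.1}$$

### 5.2. A single slice

Write $T=T_{y_0}/y_0=\bigoplus_{k\ge2}\bar A_k$ and $K_j=(T_{y_0}\cap W_j)/y_0$. Hessians at $y_0$ vanish on each $\bar A_k$. We regard them as sections on the blow-up $\tilde{\mathbb P}$ of $\mathbb PT$ along the big $\mathbb P\bar A_k$, with the exceptional divisors removed once.

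**Lemma 5.1.**

1. *The only dependencies among the generators of $W_j$ are those used above. The blocks of $O(\log m)$ distinct groups avoiding the slices $j,j-1,j-2$ increase $\dim(W_j+T_{y_0})$ by the sum of their sizes.*
2. *We have $\dim K_j\le0.7\,b$. The space $K_j$ contains no $\bar A_k$, and at most $70\%$ of each big $\bar A_k$. The bound on the dimension also holds at a second general point, with $W_j+T_{y_0}$ in place of $W_j$.*
3. *A subspace of $T$ of dimension at most two meets $K_j$ nontrivially only for $j$ in at most $t$ arcs.*
4. *The Hessians of all forms in all the spaces $(W_j+T_{y_0})^\perp$ have a common zero locus of dimension at most $b/4$ in $\tilde{\mathbb P}$.*

*Proof.* First consider only the tangent spaces of the slice and, for $d=3$, the tensors and points coming from slices $j-1$ and $j-2$. Let $C_j$ be spanned by the $z_i$ of the slice, and $B_j$ by all the $b_i$ involved. The span of these generators lies between $B\otimes C_j$ and $B\otimes C_j+B_j\otimes C$.

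We check that it has the expected dimension in a specialization with $\dim B_j\le(1-2\eta)b$ and $\dim B_j\cap B^0=O(\log m)$. A *row* is a subspace $\beta\otimes C$, for $\beta$ in a basis of $B$. Put $s=s_j$ and $p=c/n_3$.

*Case $p=1$.* Take the $b_i$ as part of the basis. The rows of the slice itself are full. A row of a sending slice contains $s+s/2+O(1)<c$ independent vectors. If $3s>0.9\,b$, then $s\le0.36\,c$, and we specialize the free points of the two sending slices to share their rows. A row then contains $2s+O(1)<c$ independent vectors, and at most $0.7\,b$ rows are used. We find that $K_j$ is the direct sum of the spans of the $b_i$ and of the $z_i$ of the slice, where $s\le b/3+O(1)$.

*Case $p=2$.* Here $s\le n_3$ and $s\le2b/3+1$, and no specialization is needed. The row of $y_i$ contains $T_{z_i}$ and the other $z_k$. Apart from the partner of $z_i$ in a pair, these are independent, because the $A_3$-components of all $s$ points are independent. The space $K_j$ is the sum of a subspace of $\langle b_i\rangle$ and of $(T_{z_0}\cap(C_j+z_0))/z_0$. The latter is zero if $s<n_3$. If $s=n_3$, it is a line, which moves in a family of dimension $n_3-o(n_3)$ as the $A_4$-components of the free points vary.

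*Case $n_3<b^{1/100}$.* Here $(\dim Z)^2=o(c)$. Spread the free $b_i$ evenly over $\lfloor b/2\rfloor$ general vectors. Each row contains at most $2s/b+O(1)$ tangent spaces of $Z$, together with general lines and points. Their total dimension is at most $0.6\,c$, so Lemma 2.3 applies. Two more general points can be included, so $K_j=0$.

*Remaining case.* Now $p\ge3$. In $A_3$ and in each big factor, choose a general subspace $A_k'$ of dimension $\lfloor(1-3\eta)n_k\rfloor$. Put the free points and two more points in the resulting smaller format.

Their tangent spaces in this format are independent. Indeed, their dimensions add up to at most $98\%$ of its dimension, so Lemma 2.3 applies if $u/m^2\to\infty$. If $u=O(m^2)$, the smaller format has at least three factors and its own parameter $\sigma$ is bounded. Since $s+\dim Z<0.9\,c$, the flattening argument of section 2 or Corollary 4.6 applies to it.

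Choose complements of $A_2'$ and $A_3'$ containing the components of the group points of the slice. The remaining parts of the span then split into copies of $C$, of $A_2'\otimes A_4\otimes\dots\otimes A_d$, and of the products omitting one later factor. Each copy contains at most one tangent space or one fiber $A_2'$, together with $O(\log m)$ lines and at most $s+2$ points. The lines can be specialized to disjoint coordinate lines outside the tangent space. The total is at most $90\%$ of the dimension of the copy, so (G1) gives independence. Again $K_j=0$.

In all four cases, now pass to the quotient by $B_j\otimes C+B\otimes C_j$, with the components of the two extra points added. The image of $B^0\otimes C^0$ is $\bar B^0\otimes\bar C^0$, where $\dim\bar B^0\ge\eta b/2$ and $\dim\bar C^0\ge\frac13\dim C^0$.

Consider the groups in (1), and those that meet slices $j,j-1,j-2$ without having a pair in slice $j$. There are $O(\log m)$ of them, and the images of their lines in $\bar C^0$ are independent by (G1). So their blocks and their remaining points are independent.

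The other groups contain $o(u)$ points in total, and we add them one group at a time. By averaging over a basis of $\bar C^0$, the space $\bar B^0\otimes z$ keeps at least half its dimension modulo the earlier ones, for general $z$. This exceeds the size of the group, so its points are independent. This proves (1) and (2).

For (3), only $p\le2$ matters. The $b_i$ of a slice may be chosen inside a general subspace of codimension $\lfloor\eta b/2\rfloor$, independently for different arcs. Meeting a given plane costs at least $\eta b/2-3$ conditions per arc, whereas planes depend on fewer than $2b$ parameters. The same count applies to the other summand of $K_j$.

For (4), semicontinuity lets us use the specializations above, for the middle slice of each arc. For a big factor write $U=A_k\otimes U'$. In each case,
$$W_j+T_{y_0}\subset A_{k,j}\otimes U'+A_k\otimes U_j' .$$
Here $A_{k,j}$ contains $A_k^0$ and the component of $y_0$. Modulo these, it is a general subspace of codimension at least $\eta n_k/2$. The space $U_j'$ is spanned by the components in $U'$ of $y_0$ and of the points involved. By the descriptions above, it contains a given nonzero tangent direction at $y_0$ for at most $t$ arcs.

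The products $g\otimes g'$ with $g\in A_{k,j}^\perp$ and $g'\in U_j'^\perp$ have Hessians $g(w_k)\,dg'(w')$. At a common zero in $\tilde{\mathbb P}$, they force every big component into the image of $A_k^0$. On an exceptional divisor, this includes the components of the normal direction. So the common zeros lie in the strict transform of the image of $\bigoplus A_k^0$, which has dimension at most $b/4$. ∎

### 5.3. Moving the conditions

**Lemma 5.2.** *For general $\alpha_i$, the limit has dimension $rn$. A general element of $G$ annihilates such a limit.*

*Proof.* By Lemma 5.1(1) and (G1),
$$\dim\Phi_j=v-s_jm+\Omega+\pi_j-\pi_j' .$$
These numbers add up to $a\Omega+m+\varepsilon$. Their partial sums are $j(\Omega+\varepsilon/a)+O(m)$, with an implied constant independent of $\kappa$.

Reserve $t+1$ slices from distinct arcs. Their spaces $K_j$ have zero intersection. Let $m_j$ be the drop in dimension as these spaces are intersected in turn, starting from $T$, and put $m_j=0$ for the other slices. Split $\varepsilon=\sum\varepsilon_j$ into nonnegative integers with partial sums $j\varepsilon/a+O(1)$. We may require any one $\varepsilon_j$ to be positive.

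For the pairs of slice $j$, choose $\alpha_i\in\{e_{j+3},e_{j+4}\}$, which assigns the block to one of these two slices. Of each size, assign one third to each slice. The subset sums of the last third include every integer in $[2,\Omega/4]$, and $\Omega/m$ is large when $\kappa$ is large. So we can make slice $j$ receive blocks of total size exactly $\dim\Phi_j-m_j-\varepsilon_j$.

By Lemma 5.1(1) and (G1), this leaves a space of dimension $m_j+\varepsilon_j$ in slice $j$, and the differentials from the reserved slices span $T^*$. So the solution space has dimension $\varepsilon$. This proves the first assertion.

For the second, we remove the conditions (5.1) one size at a time. The derivative of (5.1) in $\alpha_i$ is onto exactly when $H$ has rank $w$ as a map $P\to A^*$. By Lemma 2.2, it suffices to check this for each block $P$ of the smallest remaining size $w$, for a general solution $H$ of the remaining conditions.

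If $w>2$, use the assignment above for the remaining blocks. The removed blocks leave at least $w$ dimensions in each slice. By Lemma 5.1(1) and (G1), each unreserved slice far from the arc of $P$ contributes an arbitrary linear form on $P$ modulo its points. The reserved slices then restore the equation $\sum df_j(y_0)=0$. So $H$ has rank $w$ on $P$.

Let $w=2$. Choose unreserved slices $j$ and $j'$ far from each other and from $P$, with $\varepsilon_j>0$. Take a block $P'$ of size two assigned to $j'$, and change its vector to $e_{j'}+e_j$. The system is triangular, so the conditions stay independent.

For the moment, omit the free points that are not generators of $W_j$ or $W_{j'}$, and let $f_j$ be a general solution in slice $j$. It is nonzero on $P$ and on $P'$. It is also irreducible by Bertini's theorem, since a fixed factor would put some $\bar A_k$ inside $K_j$.

Let $G'$ be the space of solutions in slice $j'$, with the condition on $P'$ weakened to proportionality with $f_j$. It does not contain $f_j$, which is smooth at the free points of slice $j'$. So $G'$ restricts injectively to the hypersurface $f_j=0$.

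Now choose the omitted points generally on this hypersurface, as (G2) permits. By (G1) they impose independent conditions on $G'$, and they leave a form that is not proportional to $f_j$ on $P$. Scaling a general such form gives $f_{j'}$, and $H$ has rank two on $P$. ∎

### 5.4. The Hessian

**Proposition 5.3.** *Under the assumptions of this section, the format is regular.*

*Proof.* By Lemma 5.2, it suffices to show that a general $H\in G$ has a Hessian of maximal rank at $a_0\otimes y_0$. We have $\dim\Phi_j\ge3m$. So $J=(J_j)=(df_j(y_0))$ is general in the space
$$\mathcal J=\Big\{(J_j):\ J_j\in K_j^\perp,\ \sum J_j=0\Big\}.$$
Outside any $t+1$ slices from distinct arcs, the $J_j\in K_j^\perp$ can be chosen independently. By Lemma 5.1(3), for each $w\ne0$ in $T$,
$$\text{the condition } Jw=0\text{ has codimension at least }0.9\,a\text{ in }\mathcal J. \tag{5.2}$$

We claim that $J$ has maximal rank on $Q$, where $Q$ is $T$ or a big $\bar A_k$. If $\dim Q\le0.8\,a$, this follows from (5.2). Otherwise, suppose that $J|_Q$ has a kernel vector $w\neq0$ and a nonconstant relation $\sum\gamma_jJ_j|_Q=0$.

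Since $J$ has the largest rank on $Q$ among the elements of $\mathcal J$, we have $\sum\gamma_jJ_j'(w)=0$ for all $J'\in\mathcal J$. So there is $w'\in T$ with $\gamma_jw-w'\in K_j$ for all $j$. By Lemma 5.1(3), after subtracting a constant, $\gamma$ is supported on $t$ arcs. But the $J_j|_Q$ on these arcs are jointly general in spaces of dimension at least $0.3\dim Q>a/5$, and there are fewer than $a/5$ of them. So they are linearly independent, which proves the claim.

Finally, let $(\alpha,w)$ lie in the kernel of the Hessian of $H$, and suppose $w\ne0$. Then $Jw=0$, so $w$ lies in no big $\bar A_k$, because $n_k\le a$. By Bertini's theorem, the kernel of a general member of a linear system of quadrics lies in its base locus. Hence, for every $j$, the Hessians of all forms in $\Phi_j\cap T_{y_0}^\perp$ vanish at $w$.

By Lemma 5.1(2) and (G2), this space contains a general subspace of $(W_j+T_{y_0})^\perp$ of dimension $m-\lceil 3b/4\rceil$. Together with Lemma 5.1(4), this confines $w$ to a subvariety of $\mathbb PT$ of dimension at most $3b/4$ that does not depend on $H$. By (5.2), a general $J$ kills no point of this subvariety, a contradiction.

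So the kernel of the Hessian lies in $A/a_0$ and $J$ has maximal rank, as required. ∎

*Proof of Theorem 1.1.* Only finitely many formats have $\Pi$ below a given bound. If no $\Pi_0$ existed, there would be an infinite sequence of distinct counterexamples, and we could make the reductions of section 2. By Corollary 4.6 and Proposition 5.3, a subsequence would consist of regular formats. This contradicts Proposition 2.1. ∎

Corollary 1.2 follows, because the addition map is generically finite whenever the format is generically identifiable.

## 6. Conclusions

In all sufficiently large tensor spaces, a generic tensor of subgeneric rank has a unique decomposition unless it belongs to one of the two known families. For balanced formats with $\underline r>n_1$, the proof also shows that the Hessian test of [11] succeeds at the largest identifiable subgeneric rank.

Two questions remain. The first is to find a value of $\Pi_0$ small enough that computation can settle the remaining formats; the constants used here are far too large for that. The second concerns the rank $\underline r+1$. We have not treated it, so the generic rank and the identifiability of perfect formats are not decided here.
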